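\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\CT}{\operatorname{CT}}

\begin{document}
\title{Slow mixing on Cambrian fans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal cones of a Cambrian fan are the vertices of a regular graph, which is also the exchange graph on clusters and the $1$-skeleton of a generalized associahedron. In type $A_r$ it is the flip graph on triangulations of a polygon, and Aldous conjectured that random walk on it has relaxation time of order $r^{3/2}$. We disprove this conjecture by a polynomial factor. For every irreducible finite Coxeter group of rank $r$, the relaxation time is at least a constant times $r^{1.64}$. The same bound holds for nearest neighbor interchanges on phylogenetic trees, the other form of Aldous's problem. The proof associates a renewal set to a random cluster and studies the probability that this set meets an independent random fractal.
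\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Several families of objects counted by the Catalan number of a finite Coxeter group $W$ come with a notion of adjacency. Two \emph{clusters} \cite{FZ} are adjacent when they differ in a single root. Two maximal cones of a \emph{Cambrian fan} are adjacent when they share a wall, or equivalently when they form a cover in the Cambrian lattice \cite{Rea}. Reading and Speyer \cite[Theorem~1.1 and Corollary~8.1]{RS} proved that these notions define the same graph $G(W)$, the $1$-skeleton of the generalized associahedron. If $W$ has rank $r$, then $G(W)$ is connected and $r$-regular. In type $A_r$ it is the flip graph on triangulations of an $(r+3)$-gon, or the rotation graph on binary trees.

Two basic measurements of such a graph are its diameter and its spectral gap. The diameter in type $A$ was determined in \cite{STT,Pou}. This paper concerns the gap. For a connected graph $G$, the smallest nonzero eigenvalue of the Laplacian is
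\begin{equation}\label{rayleigh}
\lambda(G)=\min_f\ \frac{\sum_{\{u,v\}}\bigl(f(u)-f(v)\bigr)^2}{\sum_v\bigl(f(v)-\bar f\,\bigr)^2}.
\end{equation}
Here $f$ ranges over nonconstant real functions on the vertices, $\bar f$ is the mean of $f$, and the upper sum is over edges. If $G$ is $d$-regular, the \emph{relaxation time} of simple random walk on $G$ is $d/\lambda(G)$.

Aldous \cite{Ald94,Ald03} conjectured that the relaxation time in type $A_r$ has order $r^{3/2}$, that is, that $\lambda(G(A_r))$ has order $r^{-1/2}$. Molloy, Reed and Steiger \cite{MRS} proved a lower bound of order $r^{3/2}$, and we know of no earlier improvement on it. Later work lowered the upper bound toward the conjectured value. McShine and Tetali \cite{MT} obtained $O(r^4)$. Up to logarithmic factors, Eppstein and Frishberg \cite{EF} obtained $O(r^3)$, and Alev, Frishberg, Sarantis and Tetali \cite{AFST} obtained $O(r^2)$. Chang, Defant and Frishberg \cite{CDF} gave polynomial upper bounds in types $B$ and $D$.

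The main result of this paper is that the conjecture is false, and that even its exponent is wrong.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every irreducible finite Coxeter group $W$ of rank $r$,
\[\lambda(G(W))\le C\,r^{-0.64}.\]
Thus simple random walk on $G(W)$ has relaxation time at least $r^{1.64}/C$.
\end{theorem}

The lazy walk on a $d$-regular graph $G$ needs at least $(2d/\lambda(G)-1)\log 2$ steps to come within total variation distance $1/4$ of equilibrium from the worst starting vertex \cite[Theorem~12.5]{LP}. This gives the following consequence.

\begin{corollary}
The lazy random walk on the clusters of an irreducible finite Coxeter group of rank $r$ has mixing time $\Omega(r^{1.64})$. In particular, the flip walk on triangulations of a convex $N$-gon has mixing time $\Omega(N^{1.64})$.
\end{corollary}

Aldous \cite{Ald03} also posed his problem for the walk on cladograms by branch rotations, known in phylogenetics as nearest neighbor interchanges. The proof of Theorem~\ref{main} applies to that walk with little change.

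\begin{theorem}\label{clad}
The nearest neighbor interchange walk on cladograms with $N$ leaves has relaxation time $\Omega(N^{1.64})$.
\end{theorem}

No single bottleneck accounts for Theorem~\ref{main}. Eppstein and Frishberg \cite{EF} showed that the edge expansion of $G(A_r)$ is $\Omega(r^{-1/2}/\log r)$. Thus an indicator function in \eqref{rayleigh} can improve on the conjectured bound by at most a logarithm. We use instead the average of the indicators of many random cuts. The numerator of \eqref{rayleigh} then counts the edges lying in the boundaries of two independent cuts, and this overlap can be much smaller than either boundary.

To construct the cuts, we associate to a cluster $T$ a set $X(T)$ of integers, which changes by at most one point along each edge of $G(W)$. For random $T$, it resembles the zero set of a simple random walk. A random set $Y$, of dimension slightly more than $4/5$, cuts the clusters into those for which $X(T)$ comes near $Y$ and those for which it does not. The overlap of two such cuts is governed by the probability that $X(T)$ avoids two independent copies of $Y$. The key estimate, Proposition~\ref{avoid}, shows that avoiding two copies is polynomially less likely than avoiding one.

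The probabilistic tools have well-known antecedents. Intersections of renewal sets are classical \cite{Haw}, and the exponent that we bound is an analogue of the intersection exponents of random walks \cite{Law}. The difference of two of the tokens in Section~\ref{avoid sec} is an oscillating random walk in the sense of \cite{Kem,RF}. Piecewise power functions are used as Lyapunov functions for such walks in \cite{MPW}. Our contribution is the test function, together with the estimate for three sets.

We do not determine the true exponent. If it exists in type $A$, then Theorem~\ref{main} and \cite{AFST} place it between $1.64$ and $2$. None of the earlier mixing bounds is used in our proofs.

Sections~\ref{renewal sec} and~\ref{cluster sec} collect the facts we need about renewal sets and random clusters. Section~\ref{avoid sec} contains the key estimate. We prove Theorem~\ref{main} in Section~\ref{proof sec} and Theorem~\ref{clad} in Section~\ref{clad sec}.

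\section{Renewal sets}\label{renewal sec}

In this section we define renewal sets and bridges and prove two elementary lemmas. Throughout the paper, $a\lesssim b$ means that $a$ is at most a constant times $b$. The constant may depend on fixed parameters such as $\alpha$, but not on sizes or positions. We write $a\asymp b$ when $a\lesssim b\lesssim a$, and we write $t_+=\max(t,0)$.

For $0<\alpha<1$, define $K_\alpha$ and $u_\alpha$ by
\[\sum_{a\ge1}K_\alpha(a)z^a=1-(1-z)^\alpha,\qquad \sum_{x\ge0}u_\alpha(x)z^x=(1-z)^{-\alpha}.\]
Then $K_\alpha$ is a probability distribution on the positive integers. By Stirling's formula,
\begin{equation}\label{asym}
K_\alpha(a)\sim\frac{\alpha}{\Gamma(1-\alpha)}\,a^{-1-\alpha},\qquad u_\alpha(x)\asymp(1+x)^{\alpha-1}.
\end{equation}
If $\xi$ has law $K_\alpha$ and $m\ge1$, then $\PP(\xi>m)\asymp m^{-\alpha}$ and $\EE\min(\xi,m)\lesssim m^{1-\alpha}$. Writing $C_k=\frac1{k+1}\binom{2k}{k}$ for the Catalan numbers, we have
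\begin{equation}\label{half}
K_{1/2}(a)=2\,C_{a-1}4^{-a}.
\end{equation}

An \emph{$\alpha$-renewal set started at $y$} is the random set $\{y,\,y+\xi_1,\,y+\xi_1+\xi_2,\ldots\}$, where the $\xi_i$ are independent with law $K_\alpha$. It contains $y+x$ with probability $u_\alpha(x)$. An \emph{$\alpha$-bridge} on $[0,n]$ is a random set with law
\[\nu_\alpha\bigl(\{0=x_0<x_1<\cdots<x_k=n\}\bigr)=\frac1{u_\alpha(n)}\prod_{i=1}^kK_\alpha(x_i-x_{i-1}).\]
This law is invariant under the reflection $x\mapsto n-x$. We always take $n$ to be large.

\begin{lemma}\label{bridge}
Let $Z$ be an $\alpha$-bridge on $[0,n]$, and let $y,y'$ be integers in $[n/4,3n/4]$.
\begin{enumerate}
\item[(i)] $\PP(y\in Z)\asymp n^{\alpha-1}$ and $\PP(y,y'\in Z)\lesssim n^{\alpha-1}(1+|y-y'|)^{\alpha-1}$.
\item[(ii)] Given $y\in Z$, the sets $Z\cap[y,3n/4]$ and $Z\cap[n/4,y]$ are independent. The law of the first is at most a constant times the law of $Z'\cap[y,3n/4]$, where $Z'$ is an $\alpha$-renewal set started at $y$. The reflected statement holds for the second.
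\end{enumerate}
\end{lemma}

\begin{proof}
We omit the subscript $\alpha$. For $y\le y'$ we have
\[\PP(y,y'\in Z)=u(y)\,u(y'-y)\,u(n-y')/u(n),\]
so (i) follows from \eqref{asym}. The independence in (ii) follows from the product form of $\nu$.

Let $b=\lfloor 3n/4\rfloor$, and consider a possible value of $Z\cap[y,b]$ with largest point $z$. The ratio of its probabilities under the two laws is
\[\frac{\sum_{b<w\le n}K(w-z)\,u(n-w)}{u(n-y)\,\PP(\xi>b-z)}.\]
For $w\le 7n/8$ we have $u(n-w)\lesssim u(n-y)$, so these terms contribute a bounded amount to the ratio. The remaining terms of the numerator have sum $\lesssim n^{-1-\alpha}n^{\alpha}=n^{-1}$. The denominator is $\gtrsim n^{\alpha-1}n^{-\alpha}=n^{-1}$. Thus the ratio is bounded.
\end{proof}

The second lemma describes the effect of one step on a power function. For $0<\theta<\alpha<1$, put
\[\rho(\alpha,\theta)=\frac{\sin\pi(\alpha-\theta)}{\sin\pi\alpha}.\]

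\begin{lemma}\label{drift}
Let $0<\theta<\alpha<1$ and let $\xi$ have law $K_\alpha$. There is a constant $B=B(\alpha,\theta)>0$ such that, as $R\to\infty$,
\begin{align*}
\EE(\xi-R)_+^\theta&=\bigl(B+o(1)\bigr)R^{\theta-\alpha},\\
R^\theta-\EE(R-\xi)_+^\theta&=\bigl(\rho(\alpha,\theta)B+o(1)\bigr)R^{\theta-\alpha}.
\end{align*}
\end{lemma}

\begin{proof}
Divide the left sides by $\frac{\alpha}{\Gamma(1-\alpha)}R^{\theta-\alpha}$. By \eqref{asym} and dominated convergence, the resulting sums converge respectively to
\begin{align*}
\int_1^\infty(t-1)^\theta\,t^{-1-\alpha}\,dt&=\frac{\Gamma(1+\theta)\Gamma(\alpha-\theta)}{\Gamma(1+\alpha)},\\
\int_0^\infty\bigl(1-(1-t)_+^\theta\bigr)t^{-1-\alpha}\,dt&=\frac{\Gamma(1+\theta)\Gamma(1-\alpha)}{\alpha\,\Gamma(1+\theta-\alpha)}.
\end{align*}
The first is a beta integral, and the second becomes one after integration by parts. The second divided by the first is
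\[\frac{\Gamma(\alpha)\Gamma(1-\alpha)}{\Gamma(\alpha-\theta)\Gamma(1-\alpha+\theta)},\]
which equals $\rho(\alpha,\theta)$ by Euler's reflection formula.
\end{proof}

\section{The cluster complex}\label{cluster sec}

In this section we define the set $X(T)$ and compare it with a $\frac12$-bridge. Irreducible finite Coxeter groups of rank greater than $8$ have type $A$, $B$ or $D$. We fix one of these types and take the rank $r$ to be large.

We use the polygon models of \cite[Section~3.5]{FZ}. In type $A_r$, the almost positive roots are the diagonals of a convex $(r+3)$-gon. In type $B_r$, they are the orbits of diagonals of a regular $(2r+2)$-gon under the half-turn. In type $D_r$, they are the orbits of diagonals of a regular $2r$-gon, except that each diameter occurs in two colors and diameters of the same color are not considered to cross. In each type, the clusters are the maximal sets of pairwise noncrossing roots. Their number, written $\Cat_r$, is respectively
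\begin{equation}\label{cat}
C_{r+1},\qquad\binom{2r}{r},\qquad\binom{2r}{r}-\binom{2r-2}{r-1}.
\end{equation}
Thus $\Cat_r\asymp4^rr^{-3/2}$ in type $A$, and $\Cat_r\asymp4^rr^{-1/2}$ in types $B$ and $D$.

Let $n=\lfloor r/4\rfloor$, and label $2n+1$ consecutive vertices of the polygon $0,1,\ldots,2n$. A \emph{chord} $[i,j]$ is a diagonal joining labeled vertices $i<j$. In types $B$ and $D$, a chord is never a diameter, and it stands for its orbit. The chord $[i,j]$ has \emph{length} $j-i$ and \emph{covers} the vertices $x$ with $i<x<j$.

A cluster containing a chord of length $a$ triangulates the polygon under that chord, in one of $C_{a-1}$ ways. Deleting the covered vertices, and their antipodes in types $B$ and $D$, leaves an arbitrary cluster of the same type and of rank $r-a+1$. We call this bijection \emph{cutting} along the chord. One can cut along several chords that cover disjoint sets of vertices.

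Call a chord $[i,j]$ \emph{low} if $j\le n$. For a cluster $T$, define
\[X(T)=\{x\in\{0,\ldots,n\}:\text{no low chord of $T$ covers }x\}.\]
This set contains $0$ and $n$. Consecutive points of $X(T)$ are joined either by a side of the polygon or by a maximal low chord of $T$.

\begin{example}
Suppose $n=6$ and the low chords of $T$ are $[0,2]$, $[3,5]$ and $[3,6]$. Then $X(T)=\{0,2,3,6\}$. Exchanging $[3,5]$ for $[4,6]$ does not affect $X(T)$. Exchanging $[3,6]$ adds the point $5$.
\end{example}

\begin{lemma}\label{moves}
If $T$ and $T'$ are adjacent clusters, then $X(T)$ and $X(T')$ are equal or differ by a single point. Given $T$ and $x\in X(T)$, at most one neighbor $T'$ of $T$ has $X(T')=X(T)\setminus\{x\}$.
\end{lemma}

\begin{proof}
Write $T'=(T\setminus\{d\})\cup\{d'\}$. If neither $d$ nor $d'$ is a low chord, then $X(T)=X(T')$.

Suppose both are low chords. They cross, so they are the diagonals of a quadrilateral. A diagonal of the polygon which crosses a side of this quadrilateral also crosses $d$ or $d'$. By maximality, the longest side of the quadrilateral therefore belongs to both $T$ and $T'$. It is a low chord covering everything that $d$ or $d'$ covers, so again $X(T)=X(T')$.

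By symmetry, it remains to treat the case where only $d'$ is a low chord. Let $x$ be the third vertex of the triangle of $T'$ directly under $d'$. Every other vertex covered by $d'$ is also covered by a chord under $d'$, and such chords belong to $T$. Thus $X(T')=X(T)\setminus\{x\}$. If $x\in X(T)$, then $d'$ joins the two neighbors of $x$ in $X(T)$, so $T$ and $x$ determine $d'$. They also determine $d$, which is the only element of $T$ crossing $d'$.
\end{proof}

For the rest of the section, $T$ is a uniformly random cluster.

\begin{lemma}\label{dom}
For every set $A$, we have $\PP(X(T)=A)\lesssim\nu_{1/2}(A)$.
\end{lemma}

\begin{proof}
Let $A=\{0=x_0<\cdots<x_k=n\}$, let $a_i=x_i-x_{i-1}$ and let $s=r-n+k$. By cutting, the number of clusters with $X(T)=A$ is $N\prod_iC_{a_i-1}$. Here $N$ counts the clusters of rank $s$ having no chord within a given boundary arc of $k$ edges.

A cluster has a chord within this arc if and only if it has one of length $2$. There are $\binom{k-j}{j}$ sets of $j$ noncrossing chords of length $2$ within the arc, so inclusion-exclusion gives
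\[N=\sum_j(-1)^j\binom{k-j}{j}\Cat_{s-j}.\]
Put $v=z+z^{-1}$, and let $\CT$ denote the constant term in $z$. We use the Chebyshev identity
\[\sum_j(-1)^j\binom{k-j}{j}v^{k-2j}=z^k+z^{k-2}+\cdots+z^{-k}=:U_k.\]

In type $B$ we have $\Cat_s=\CT\,v^{2s}$, so $N=\CT\,v^{2s-k}U_k$. This is a sum of distinct coefficients of $v^{2s-k}$, and so lies between $0$ and $2^{2s-k}$. In type $D$, by \eqref{cat}, $N$ is the same number minus the corresponding number for $s-1$. So again $N\le2^{2s-k}$.

In type $A$ we have $\Cat_s=\CT\,(1-z^2)v^{2s+2}$. Let $t=2s+2-k$, and let $b_i$ be the coefficient of $z^i$ in $v^t$. Since $(1-z^2)U_k=z^{-k}-z^{k+2}$,
\[N=b_k-b_{k+2}=\frac{(k+1)\,b_k}{s+2}\le\frac{2^t}{s+2}.\]
The inequality holds because $b_k$ is the smallest of the $k+1$ numbers $b_{-k},b_{-k+2},\ldots,b_k$.

Since $s\asymp r$ and $2s-k=2r-2n+k$, in all three types $N/\Cat_r\lesssim\sqrt n\,2^k4^{-n}$. By \eqref{half} and \eqref{asym},
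\[\PP(X(T)=A)\lesssim\sqrt n\,\prod_iK_{1/2}(a_i)\asymp\nu_{1/2}(A).\qedhere\]
\end{proof}

From now on, $I$ denotes the set of integers in $[n/3,2n/3]$.

\begin{lemma}\label{lower}
We have $\PP(X(T)\cap I=\emptyset)\gtrsim1$. For each $x\in I$, we have $\PP(x\in X(T))\gtrsim n^{-1/2}$.
\end{lemma}

\begin{proof}
For $0\le i<x<j\le2n$, cutting shows that $(i,x,j)$ is a triangle of $T$ with probability
\[C_{x-i-1}\,C_{j-x-1}\,\frac{\Cat_{r-(j-i)+1}}{\Cat_r}\asymp(x-i)^{-3/2}(j-x)^{-3/2}.\]

Consider the triples with $0\le i<n/3$, $x\in I$ and $2n/3<j\le n$. There are $\asymp n^3$ of them, and each is a triangle of $T$ with probability $\gtrsim n^{-3}$. If $(i,x,j)$ is a triangle of $T$, then $[i,j]$ is the innermost chord of $T$ that covers all of $I$. Hence these events are disjoint, and each implies $X(T)\cap I=\emptyset$.

Now fix $x\in I$ and consider the triples $(x,x+1,j)$ with $n<j\le2n$. Each is a triangle of $T$ with probability $\gtrsim n^{-3/2}$, and these events are disjoint. Each implies $x\in X(T)$, since a low chord covering $x$ would cross $[x,j]$.
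\end{proof}

\section{Avoiding two renewal sets}\label{avoid sec}

In this section we prove the key estimate. Fix
\[\beta=0.805,\qquad\eta=3/16,\qquad\kappa=0.6175.\]
We use that $\beta>\frac12$, that $2\eta<\frac12$, and that
\begin{equation}\label{param}
\frac{\sin\pi\beta}{\sin\pi(\beta-\eta)}<\kappa<\sqrt{\cos2\pi\eta}.
\end{equation}
The left side of \eqref{param} is $\sin35.1^\circ/\cos21.15^\circ=0.6165\ldots$, and the right side is $\sqrt{\cos67.5^\circ}=0.6186\ldots$. In the notation of Lemma~\ref{drift}, \eqref{param} says that $\kappa\,\rho(\beta,\eta)>1$ and $\kappa^2<\rho(\frac12,2\eta)$.

Given a positive integer $M$, define a function on $\ZZ$ by
\[g(D)=\begin{cases}\kappa D^\eta&\text{if }D>M,\\0&\text{if }|D|\le M,\\|D|^\eta&\text{if }D<-M.\end{cases}\]

\begin{lemma}\label{super}
There are $M$ and $\epsilon>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $D>M$ and $\xi$ has law $K_\beta$, then $\EE\,g(D-\xi)\le g(D)$.
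\item[(ii)] If $D<-M$ and $\xi$ has law $K_{1/2}$, then
\[\EE\bigl[g(D+\xi)^2\bigr]\le\bigl(1-\epsilon|D|^{-1/2}\bigr)\,g(D)^2.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_0(D)=\kappa D_+^\eta+(-D)_+^\eta$. Then $g\le g_0$, with equality for $|D|>M$. So it is enough to prove both inequalities for $g_0$ when $|D|$ is large. By Lemma~\ref{drift}, as $R\to\infty$,
\begin{align*}
\EE\,g_0(R-\xi)-g_0(R)&=B(\beta,\eta)\bigl(1-\kappa\,\rho(\beta,\eta)+o(1)\bigr)R^{\eta-\beta},\\
\EE\bigl[g_0(\xi-R)^2\bigr]-g_0(-R)^2&=B(\tfrac12,2\eta)\bigl(\kappa^2-\rho(\tfrac12,2\eta)+o(1)\bigr)R^{2\eta-1/2},
\end{align*}
where $\xi$ has law $K_\beta$ in the first line and $K_{1/2}$ in the second. Both leading coefficients are negative by \eqref{param}.
\end{proof}

We fix such $M$ and $\epsilon$ for the rest of the paper. Two sets of integers are \emph{far} from each other if no point of one is within distance $M$ of a point of the other.

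\begin{proposition}\label{avoid}
Let $X$ be a $\frac12$-renewal set started at $0$. Let $Y$ and $Y'$ be $\beta$-renewal sets started at integers $y,y'\in[-M,M]$, and suppose that $X$, $Y$ and $Y'$ are independent. Then for all integers $m\ge0$,
\[\PP\bigl(X\cap(0,m]\text{ is far from }Y\cup Y'\bigr)\lesssim(1+m)^{-2\eta}.\]
\end{proposition}

\begin{proof}
We may assume that $m\ge1$. We explore the three sets with tokens $p\in X$, $q\in Y$ and $q'\in Y'$. Initially $p$ is the first positive point of $X$, while $q=y$ and $q'=y'$. To \emph{advance} a token is to move it to the next point of its set, revealing one new independent increment. Let
\[H=g(p-q)\,g(p-q'),\]
and write $H_t$ for the value of $H$ after $t$ moves. Since $K_{1/2}$ has a finite moment of order $2\eta$, we have $\EE H_0\lesssim1$.

Stop as soon as $p>m$, or $H=0$, or $H\ge m^{2\eta}$. Until then, proceed as follows. If $q<p$, advance $q$. Otherwise, if $q'<p$, advance $q'$. Otherwise, advance $p$. Each move advances a token lying in $[-M,m]$, so the total number $\tau$ of moves is bounded. Let $N$ be the number of moves of $p$.

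Before a move we have $H\ne0$, so $|p-q|$ and $|p-q'|$ both exceed $M$. By Lemma~\ref{super}(i), a move of $q$ or $q'$ does not increase $H$ in conditional expectation.

Consider a move of $p$, and let $R=\min(q-p,\,q'-p)>M$. By the Cauchy--Schwarz inequality and Lemma~\ref{super}(ii), the conditional expectation of the new value of $H$ is at most
\[\bigl(1-\epsilon R^{-1/2}\bigr)^{1/2}H\le H-\tfrac\epsilon2\,R^{-1/2}H.\]
Now $R^{2\eta}\le H<m^{2\eta}$, so $R<m$. Since $2\eta<\frac12$, it follows that
\[R^{-1/2}H\ge R^{2\eta-1/2}\ge m^{2\eta-1/2}.\]
Summing over the moves, we obtain
\begin{equation}\label{stopped}
\EE H_\tau+\tfrac\epsilon2\,m^{2\eta-1/2}\,\EE N\le\EE H_0\lesssim1.
\end{equation}

Suppose $X\cap(0,m]$ is far from $Y\cup Y'$. Then $H\neq0$ whenever $p\le m$, so at time $\tau$ either $H\ge m^{2\eta}$ or $p>m$. The first possibility has probability $\lesssim m^{-2\eta}$, by \eqref{stopped} and Markov's inequality.

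In the second case, the revealed increments $\xi_1,\ldots,\xi_{N+1}$ of $X$ satisfy $\sum_i\min(\xi_i,m)\ge m$. The decision to reveal an increment is made before that increment is seen. Thus Wald's identity and \eqref{stopped} give
\[\EE\sum_{i=1}^{N+1}\min(\xi_i,m)=(1+\EE N)\,\EE\min(\xi_1,m)\lesssim m^{1/2-2\eta}\,m^{1/2}.\]
By Markov's inequality, the second possibility also has probability $\lesssim m^{-2\eta}$.
\end{proof}

\begin{remark}
The intersection of a $\frac12$-renewal set and an independent $\beta$-renewal set, both started at $0$, is a renewal process with renewal function $u_{1/2}u_\beta$. It therefore misses $(0,m]$ with probability of order $m^{-(\beta-1/2)}=m^{-0.305}$. Proposition~\ref{avoid} gives the exponent $0.375$ for two copies. The difference $0.07$ will be gained twice, once on each side of a point, and this accounts for the passage from $1.5$ to $1.64$.
\end{remark}

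\section{Proof of the spectral bound}\label{proof sec}

In this section we construct the test function and prove Theorem~\ref{main}. Assume that $n>12M$. Let $Y$ be a $\beta$-bridge on $[0,n]$. For $A\subseteq\{0,\ldots,n\}$, define
\[F(A)=\PP\bigl(A\cap I\text{ is not far from }Y\bigr),\qquad\partial_xF(A)=F(A)-F(A\setminus\{x\}).\]
The function $F$ takes values in $[0,1]$ and is increasing with respect to inclusion. The next two propositions bound its sensitivity to deletions from above and its variance from below.

\begin{proposition}\label{energy}
If $X$ is a $\frac12$-bridge on $[0,n]$, then
\[\EE\sum_{x\in X}\bigl(\partial_xF(X)\bigr)^2\lesssim n^{-0.64}.\]
\end{proposition}

\begin{proof}
Only points $x\in I$ contribute. For $x\in A\cap I$, the number $\partial_xF(A)$ is the probability that $x$ is the only point of $A\cap I$ within distance $M$ of $Y$. Take $\beta$-bridges $Y$ and $Y'$ such that $X$, $Y$ and $Y'$ are independent. Then $\EE\bigl[\mathbf 1_{x\in X}(\partial_xF(X))^2\bigr]$ is at most
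\begin{equation}\label{two}
\sum_{y,y'}\PP\bigl(x\in X,\ y\in Y,\ y'\in Y',\text{ and }(X\cap I)\setminus\{x\}\text{ is far from }Y\cup Y'\bigr),
\end{equation}
where $y$ and $y'$ range over the integers within distance $M$ of $x$. The sum has $(2M+1)^2$ terms, and in each of them $y,y'\in[n/4,3n/4]$.

Fix one term. By Lemma~\ref{bridge}(i), the event that $x\in X$, $y\in Y$ and $y'\in Y'$ has probability $\lesssim n^{-1/2}n^{2\beta-2}$. Condition on this event, and put $m_+=\max I-x$ and $m_-=x-\min I$. The remaining requirement in \eqref{two} implies both of the following:
\begin{align*}
X\cap(x,x+m_+]&\text{ is far from }\bigl(Y\cap[y,3n/4]\bigr)\cup\bigl(Y'\cap[y',3n/4]\bigr),\\
X\cap[x-m_-,x)&\text{ is far from }\bigl(Y\cap[n/4,y]\bigr)\cup\bigl(Y'\cap[n/4,y']\bigr).
\end{align*}
By Lemma~\ref{bridge}(ii), these two events are conditionally independent. By the same lemma, we can estimate the first, up to a constant factor, after replacing the three bridges by renewal sets started at $x$, $y$ and $y'$. The truncation at $3n/4$ has no effect, since points beyond $3n/4$ are at distance more than $M$ from $I$. Thus Proposition~\ref{avoid} bounds the probability of the first event by a constant times $(1+m_+)^{-2\eta}$. By reflection, the second has probability $\lesssim(1+m_-)^{-2\eta}$.

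Summing over $x\in I$ and using $2\eta<1$, we find that
\[\EE\sum_{x\in X}\bigl(\partial_xF(X)\bigr)^2\lesssim n^{2\beta-5/2}\sum_{x\in I}(1+m_-)^{-2\eta}(1+m_+)^{-2\eta}\lesssim n^{2\beta-3/2-4\eta}.\]
Finally, $2\beta-\frac32-4\eta=1.61-1.5-0.75=-0.64$.
\end{proof}

\begin{proposition}\label{variance}
If $T$ is a uniformly random cluster of type $A_r$, $B_r$ or $D_r$, then $\Var F(X(T))\gtrsim1$.
\end{proposition}

\begin{proof}
Take $Y$ independent of $T$, and let $S=|X(T)\cap Y\cap I|$. By Lemmas~\ref{lower} and~\ref{bridge}(i),
\[\EE S\gtrsim n\cdot n^{-1/2}\cdot n^{\beta-1}=n^{\beta-1/2}.\]
By Lemmas~\ref{dom} and~\ref{bridge}(i), and because $\beta>\frac12$,
\[\EE S^2\lesssim n^{\beta-3/2}\sum_{x,x'\in I}(1+|x-x'|)^{\beta-3/2}\lesssim n^{2\beta-1}.\]
Hence
\[\EE F(X(T))\ge\PP(S>0)\ge\frac{(\EE S)^2}{\EE S^2}\gtrsim1.\]
On the other hand, $F(X(T))=0$ whenever $X(T)\cap I=\emptyset$. By Lemma~\ref{lower},
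\[\Var F(X(T))\ge\PP\bigl(X(T)\cap I=\emptyset\bigr)\,\bigl(\EE F(X(T))\bigr)^2\gtrsim1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\lambda(G(W))\le2r$, groups of bounded rank are handled by the choice of $C$. So assume that $r$ is large and that $W$ has type $A$, $B$ or $D$. Define $f(T)=F(X(T))$.

By Lemma~\ref{moves}, each edge of $G(W)$ along which $f$ changes joins a cluster $T$ to a cluster $T'$ with $X(T')=X(T)\setminus\{x\}$ for some $x\in X(T)$. The pair $(T,x)$ determines the edge. Therefore
\[\frac1{\Cat_r}\sum_{\{T,T'\}}\bigl(f(T)-f(T')\bigr)^2\le\EE\sum_{x\in X(T)}\bigl(\partial_xF(X(T))\bigr)^2\lesssim n^{-0.64},\]
by Lemma~\ref{dom} and Proposition~\ref{energy}. By Proposition~\ref{variance},
\[\frac1{\Cat_r}\sum_T\bigl(f(T)-\bar f\,\bigr)^2\gtrsim1.\]
Since $n=\lfloor r/4\rfloor$, the theorem follows from \eqref{rayleigh}.
\end{proof}

\begin{remark}
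For reducible $W$, the graph $G(W)$ is the Cartesian product of the graphs of the irreducible components. Its gap is the least of their gaps. Thus for every finite Coxeter group, $\lambda(G(W))\le Cm^{-0.64}$, where $m$ is the largest rank of a component.
\end{remark}

\section{Cladograms}\label{clad sec}

In this section we apply the same test function to phylogenetic trees. A \emph{cladogram} with $N$ leaves is an unrooted tree whose leaves are labeled $1,\ldots,N$ and whose other vertices have degree $3$. Each of its $N-3$ internal edges groups four subtrees into two pairs. A \emph{nearest neighbor interchange} replaces this pairing by one of the other two. These moves define a regular graph of degree $2(N-3)$.

\begin{proof}[Proof of Theorem~\ref{clad}]
Let $n=N-2$, and call the path from leaf $N-1$ to leaf $N$ the \emph{spine} of a cladogram $T$. Let $a_1,\ldots,a_k$ be the numbers of leaves in the rooted subtrees hanging from the spine, listed in order, and let
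\[X(T)=\{0,\ a_1,\ a_1+a_2,\ \ldots,\ n\}.\]
The number of rooted binary trees on $a$ labeled leaves is $(2a-3)!!=a!\,2^aK_{1/2}(a)$. So there are $n!\,2^n\prod_iK_{1/2}(a_i)$ cladograms with given $a_1,\ldots,a_k$. Thus for uniformly random $T$, the set $X(T)$ is exactly a $\frac12$-bridge on $[0,n]$.

Put $f(T)=F(X(T))$. Let $\mu$ be the law of the set associated in Section~\ref{cluster sec} to a random cluster of type $A_{4n}$. By Proposition~\ref{variance} and Lemma~\ref{dom},
\[1\lesssim\Var_\mu F\le\EE_\mu\bigl(F-\bar f\,\bigr)^2\lesssim\Var f.\]

An interchange inside a hanging subtree does not affect $X(T)$. An interchange at the edge joining a hanging subtree to the spine splits that subtree in two, and is the inverse of an interchange at an edge of the spine. So we need only consider internal edges of the spine. These correspond to the points $x\in X(T)\setminus\{0,n\}$.

One of the two interchanges at $x$ merges the two neighboring subtrees. It deletes $x$ from $X(T)$, and so changes $f$ by $\partial_xF(X(T))$. The other swaps the two subtrees. It produces a cladogram $T'$ with $X(T')\setminus\{x'\}=X(T)\setminus\{x\}$, where $x'$ corresponds to the same edge in $T'$. Since $F$ is increasing, in this case
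\[\bigl(f(T)-f(T')\bigr)^2\le\bigl(\partial_xF(X(T))\bigr)^2+\bigl(\partial_{x'}F(X(T'))\bigr)^2.\]
Hence the numerator of \eqref{rayleigh}, divided by the number of cladograms, is at most
\[2\,\EE\sum_{x\in X(T)}\bigl(\partial_xF(X(T))\bigr)^2.\]
By Proposition~\ref{energy}, this is $\lesssim n^{-0.64}$. Thus the gap is $\lesssim N^{-0.64}$, and the relaxation time is $\gtrsim N^{1.64}$.
\end{proof}

\begin{remark}
We do not expect $1.64$ to be sharp. The Cauchy--Schwarz step in Proposition~\ref{avoid} is an equality only when the tokens $q$ and $q'$ coincide, and the test function ignores everything under the maximal low chords. It remains open whether the limit of $\log\lambda(G(A_r))/\log r$ exists, and whether it is greater than $-1$.
\end{remark}

\end{document}
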